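\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,theorem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
{\theorembodyfont{\rmfamily}\newtheorem{comment}{Comment}[section]}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}

\title{Exact Hausdorff measure of the clusters\\ of the Brownian loop soup.}
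\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cC$ be the closure of a cluster of the planar Brownian loop soup with intensity $\theta\in(0,\frac12]$. Aru, Lupu and Sep\'ulveda (for $\theta=\frac12$) and Jego, Lupu and Qian showed that $\cC$ carries a Minkowski content. We prove that the exact Hausdorff gauge of $\cC$ is $g(r)=r^2(\log\frac1r\,\log\log\log\frac1r)^{1-\theta}$. More precisely, the Minkowski content of $\cC$ in the gauge $r^2(\log\frac1r)^{1-\theta}$ equals $\frac{\pi}{4\Gamma(2-\theta)}\cH_g(\,\cdot\cap\cC)$, where $\cH_g$ is the $g$-Hausdorff measure. This extends the theorem of Ray and Taylor on planar Brownian paths to every intensity at which the clusters are non-trivial. At $\theta=\frac12$, it expresses the Gaussian free field as a signed sum of Hausdorff measures. The method is adapted from Duhalde's work on the level sets of the Brownian tree.
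\end{abstract}

\section{Introduction.}

The Brownian loop soup of Lawler and Werner \cite{LW} is a Poisson collection of Brownian loops in a planar domain, with an intensity parameter $\theta$. Loops linked by a finite chain of intersecting loops belong to the same cluster. Sheffield and Werner \cite{SW} found a phase transition, which occurs at $\theta=\frac12$ in the normalisation used below (see also \cite{Lup19}). For $\theta>\frac12$ there is a single cluster. For $\theta\le\frac12$ there are infinitely many, and the outer boundaries of the outermost ones form a conformal loop ensemble. The critical clusters are the sign components of the Gaussian free field \cite{ALS2}.

For $\theta\le\frac12$ a cluster has dimension two and zero area, so its size is measured by logarithmic corrections. For a single planar Brownian path these are classical: Ray \cite{Ray} and Taylor \cite{Tay} proved that the exact Hausdorff gauge is $r^2\log\frac1r\log\log\log\frac1r$. Le Gall and Perkins \cite{LGP} found the same gauge for planar super-Brownian motion. For clusters, the known results concern the area of small neighbourhoods. Aru, Lupu and Sep\'ulveda \cite{ALS1,ALS2} proved that the critical clusters have a Minkowski content in the gauge $r^2(\log\frac1r)^{1/2}$. Jego, Lupu and Qian \cite{JLQ1,JLQ2} constructed a Minkowski content for every $\theta\le\frac12$, in an implicit gauge $r^2(\log\frac1r)^{1-\theta+o(1)}$. A Minkowski content gives no lower bound on a Hausdorff measure. Exact Hausdorff measures were recently found for SLE curves \cite{OAI,Zhan}, but to our knowledge the exact gauge of a cluster was not known for any $\theta$. We determine it for all $\theta\in(0,\frac12]$, together with the multiplicative constant.

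Our method comes from Duhalde \cite{Duh}, who proved that the local time on every level set of the Brownian tree is one half of a Hausdorff measure. Following Perkins \cite{Per88,Per89}, he passes to a discrete grid of levels, uses the conditional independence of balls to bound the mass of those that are too large, and counts those that stay too small throughout a long block of scales. Both steps are sharp, which yields the constant. The link with our problem is the following. Seen from a point and in logarithmic coordinates, the radial part of a Brownian loop is essentially a Brownian excursion. The number of times the loop crosses an annulus is the number of balls in a level set of the tree coded by this excursion. We show that this crossing number determines the mass of the cluster inside the annulus.

\medskip

Let us give the definitions. The Brownian loop measure is
$$\bm=\int_{\mathbb C}\dd z\int_0^\infty\frac{\dd\tau}{2\pi\tau^2}\,\P^{z,z}_\tau ,$$
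where $\P^{z,z}_\tau$ is the law of the Brownian bridge of duration $\tau$ from $z$ to $z$. Loops are considered up to rerooting and time change. Fix $\theta\in(0,\frac12]$ and let $\cL$ be a Poisson point process with intensity $\theta\bm$. For an open set $V$, we write $\cL_V$ for the set of loops of $\cL$ contained in $V$. A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. A \emph{cluster} of $\cL_V$ is the union of all loops that can be reached from a given one by a chain in $\cL_V$.

For small $r$ we set
$$g(r)=r^2\Big(\log\frac1r\;\log\log\log\frac1r\Big)^{1-\theta},$$
and we define the $g$-Hausdorff measure by
$$\cH_g(A)=\lim_{\eta\to0}\ \inf\Big\{\sum_i g(\diam E_i)\ ;\ A\subset\bigcup_iE_i,\ \diam E_i<\eta\Big\}.$$
The Lebesgue measure of $A$ is denoted by $|A|$. For a compact set $\cC$ and $T>0$, let
$$\mu_T^{\cC}(\dd x)=T^{1-\theta}\,\un_{\{\dist(x,\cC)<e^{-T}\}}\,\dd x .$$
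Finally, put $\beta=1/\Gamma(2-\theta)$ and $\kappa=\pi\beta/4$. Our main result is the following.

\begin{thm}\label{main}
Let $\theta\in(0,\frac12]$ and let $\Omega$ be a bounded simply connected domain. Almost surely, the closure $\cC$ of every cluster of $\cL_\Omega$ satisfies
$$0<\cH_g(\cC\cap U)<\infty\qquad\text{for every open set $U$ that meets $\cC$.}$$
Moreover, for every $k\ge1$, if $\cC$ is the closure of the cluster of the loop with the $k$-th largest diameter, then
\begin{equation}\label{mainid}
\mu_T^{\cC}\ \underset{T\to\infty}{\longrightarrow}\ \frac{\pi}{4\,\Gamma(2-\theta)}\ \cH_g(\,\cdot\cap\cC)
\end{equation}
in probability, for the weak topology of measures.
\end{thm}

Let $\Phi$ be the Gaussian free field in $\Omega$ with zero boundary values and covariance $\frac1{2\pi}\log\frac1{|x-y|}+O(1)$ near the diagonal. By \cite{ALS1,ALS2}, one can write $\Phi=\sum_k\sigma_k\nu_k$. Here the $\sigma_k$ are independent uniform signs, the supports $\cC_k$ of the $\nu_k$ are distributed as the closed clusters of the soup of intensity $\frac12$, listed by decreasing diameter, and $\nu_k=\frac12\lim_T\mu_T^{\cC_k}$. Since $\Gamma(\frac32)=\sqrt\pi/2$, Theorem \ref{main} gives the following.

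\begin{cor}
With $g(r)=r^2\sqrt{\log\frac1r\,\log\log\log\frac1r}$, one has
$$\Phi=\frac{\sqrt\pi}{4}\sum_k\sigma_k\,\cH_g(\,\cdot\cap\cC_k).$$
\end{cor}

\begin{comment}
Setting $\theta=0$ in $g$ gives the gauge of Ray and Taylor. For $\theta>0$ each individual loop is $\cH_g$-null, so the measure is carried by the points added when the closure is taken. Note also that $\theta$ is fixed in Theorem \ref{main}. We do not prove a statement that holds for all intensities simultaneously.
\end{comment}

\begin{comment}
We need crossing probabilities with their exact asymptotic constant (Proposition \ref{cross}). The idea of comparing them with a one-dimensional loop soup is due to Jego, Lupu and Qian \cite{JLQ1}. Sharp crossing estimates are also a subject of the recent preprint of Enguehard \cite{Eng}. We prove the version we use, and we claim no priority for it or for the normalisation $T^{1-\theta}$ of the Minkowski content.
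\end{comment}

Section \ref{secdet} contains deterministic facts, including two comparison lemmas that lose no constant. In Section \ref{secsoup} we recall some properties of the loop soup and prove the estimates on crossings and moments. Theorem \ref{main} is proved in Section \ref{secproof}. We first bound the mass of the squares that are too large (Theorem \ref{upper}), and then count the balls that are too small (Theorem \ref{small}).

\section{Geometric facts in the plane.}\label{secdet}

\subsection{The depths of a continuum.}

Let $D_t(x)$ be the open disc with centre $x$ and radius $e^{-t}$. The \emph{depth} of a point $w$, seen from $x$, is $\log(1/|w-x|)$. Let $\gamma$ be a compact connected set that does not contain $x$. We denote by $a(\gamma)$ and $b(\gamma)$ the smallest and the largest depth of its points. Let $U(\gamma)$ be the component of $\mathbb C\setminus\gamma$ that contains $x$, and let $b^\circ(\gamma)\in[-\infty,\infty)$ be the infimum of the depths of the points of $U(\gamma)$. Since $\partial U(\gamma)\subset\gamma$, we have $b^\circ\le b$. If $\gamma$ contains a closed curve that surrounds $x$ inside $D_s(x)$, then $b^\circ(\gamma)>s$.

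\begin{lem}\label{topo}
Suppose that $b^\circ(\gamma)\ge s$, and that the open intervals $(a(\gamma'),b^\circ(\gamma'))$ of a finite family of loops $\gamma'$ cover $[s,T]$. Then $\gamma$ meets $D_T(x)$, or is joined to $D_T(x)$ by a chain of loops of the family.
\end{lem}

\proof If $b^\circ(\gamma)>T$, then $\gamma$ meets $D_T(x)$. Otherwise some $\gamma'$ satisfies $a(\gamma')<b^\circ(\gamma)<b^\circ(\gamma')$. By the first inequality, $\gamma'$ has a point outside $U(\gamma)$. If $\gamma'$ did not meet $\gamma$, it would therefore be disjoint from $U(\gamma)$. This would give $U(\gamma)\subset U(\gamma')$, contradicting the second inequality. So $\gamma'$ meets $\gamma$, and we repeat the argument with $\gamma'$. The process stops because $b^\circ$ increases strictly. \cqfd

\subsection{Comparison lemmas for Hausdorff measures.}

The next two lemmas are variants of the classical density theorems. In \cite{Duh} the absence of a loss in the constant comes from the tree structure. Here it comes from the isodiametric inequality and from Vitali's covering lemma, for which we refer to \cite{EG}.

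\begin{lem}\label{comp1}
Let $\eps>0$ and $t_j=(1+\eps)^j$. For each $j$, tile the plane by squares of side $e^{-t_j}$, and let $Q_j(x)$ be the square containing $x$. Let $\mu$ be a finite measure carried by a compact set $\cC$. Assume that for $\mu$-a.e.\ $x$,
\begin{equation}\label{hypcomp}
\mu(Q_j(x))\le\alpha\,(t_j\log j)^{1-\theta}\,|Q_j(x)|\qquad\text{for all large $j$.}
\end{equation}
Then $\mu(A)\le(1+\eps)^2\frac\pi4\alpha\,\cH_g(A\cap\cC)$ for every Borel set $A$.
\end{lem}

\proof Let $\mu_J$ be the restriction of $\mu$ to the points where the inequality in (\ref{hypcomp}) holds for all $j\ge J$. Let $E$ be a Borel set of small diameter $r>0$, and choose $j$ such that $t_{j-2}\le\log\frac1r<t_{j-1}$. As $r\to0$, we have $e^{-t_j}=o(r)$ and $\log j\sim\log\log\log\frac1r$. The union of the squares of level $j$ that meet $E$ has diameter $(1+o(1))r$, so its area is at most $(1+o(1))\frac\pi4r^2$. Hence
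$$\mu_J(E)\le(1+o(1))(1+\eps)^2\frac\pi4\alpha\,g(r),$$
uniformly in $E$. Sum this over a covering of $A\cap\cC$, let the mesh of the covering go to $0$, and then let $J\to\infty$. \cqfd

\begin{lem}\label{comp2}
Let $\mu$ be a finite measure and $A$ a Borel set. If $\limsup_{r\to0}\mu(\overline B(x,r))/g(2r)>\alpha$ for all $x\in A$, then $\mu(A)\ge\alpha\cH_g(A)$.
\end{lem}

\proof Let $U\supset A$ be open and let $\eta>0$. The closed balls $B\subset U$ with $\diam B<\eta$ and $\mu(B)>\alpha g(\diam B)$ form a fine covering of $A$. By Vitali's lemma, there are disjoint balls $B_i$ among them such that $A\subset\bigcup_{i\le k}B_i\cup\bigcup_{i>k}5B_i$ for every $k$. We have $\sum_ig(\diam B_i)\le\mu(U)/\alpha$ and $g(5r)\le25g(r)$. Letting $k\to\infty$ and then $\eta\to0$ gives $\cH_g(A)\le\mu(U)/\alpha$. We conclude by outer regularity. \cqfd

\section{Preliminary results on the Brownian loop soup.}\label{secsoup}

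\subsection{Basic facts.}

We use the Mecke formula and the Harris--FKG inequality for Poisson processes \cite{LP}. The assumption $\theta\le\frac12$ enters through two known facts. First, in a bounded simply connected domain, every cluster is at a positive distance from the boundary \cite{SW}. Second, there are $\ell_0>1$ and $q>0$ such that
\begin{equation}\label{barrier}
\P\big(\text{no chain of $\cL_{D_0(0)}$ joins $\partial D_1(0)$ to $\partial D_{\ell_0}(0)$}\big)\ge q .
\end{equation}
Indeed, this probability tends to $1$ as $\ell_0\to\infty$, by \cite{JLQ1}.

\paragraph{The Markov property.}
The \emph{annulus} $(z,t,L)$ has inner disc $D_t(z)$ and outer disc $D_{t-L}(z)$. Consider a loop that is not contained in the outer disc. A \emph{piece} of this loop is a subpath that starts when the loop first hits the inner circle after a visit to the outer circle, and ends at its next visit to the outer circle. All the points of the loop that lie in the inner disc belong to its pieces. We write $N(\gamma)$ for the number of pieces of $\gamma$, and $N$ for the total number of pieces in the soup under consideration.

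Take finitely many annuli with disjoint outer discs contained in $V$. Let $\cG$ be the sigma-field generated by the loops of $\cL_V$ that are contained in none of the outer discs, with their pieces erased and the endpoints of the pieces retained. The spatial Markov property of the loop measure (see \cite{LW,Wer}) states the following.

\begin{quote}
Given $\cG$, the pieces are independent Brownian motions, stopped when they leave their outer disc and conditioned on their exit point. The loops contained in the outer discs form independent soups, which are independent of $\cG$ and of the pieces.
\end{quote}

This is seen by rooting a loop with $n$ pieces at the start of one of them: $\bm$ becomes $1/n$ times a cyclic product of Brownian path measures.

We need two elementary properties of a piece. The first is that conditioning on the exit point is an $h$-transform by the Poisson kernel. So, at a stopping time at which the path is in the closed inner disc, the conditioning has density $1+O(e^{-L})$. For the second, say that a piece \emph{makes a circuit} if it contains a closed curve in the annulus that surrounds the inner disc. Then
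\begin{equation}\label{circuit}
\P(\text{the piece makes no circuit})\le C e^{-cL},
\end{equation}
with absolute constants, and with or without the conditioning. Indeed, Brownian motion has a fixed chance to make a circuit at each unit of depth, and the conditioning has a bounded density until depth $t-L+1$ is reached.

\paragraph{The radial part of a loop.}
Fix the point $z$ from which depths are seen. By conformal invariance \cite{LW}, the logarithm maps $\bm$ to the loop measure of the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. Integrating out the angle leaves the loop measure of linear Brownian motion, weighted by the trace of the heat kernel of the circle,
$$w(\zeta)=1+2\sum_{k\ge1}e^{-k^2\zeta/2},$$
where $\zeta$ is the duration. Now reroot the loop at its minimum by Vervaat's transformation \cite{Ver,Lup18}. We find that under $\bm$ the depth process is $a+e$, where $(a,e)$ has distribution $\dd a\,w(\zeta(e))\,\N(\dd e)$. Here $\N$ is It\^o's measure of positive excursions, normalised by $\N(\sup e>l)=1/l$.

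Suppose that $l=t-a>L\ge1$. Then $N(\gamma)$ is the number of excursions of $e$ above $l-L$ that reach $l$. Equivalently, it is the number of balls of radius $2L$ in the $l$-level set of the tree coded by $e$. As in \cite{Duh}, it has a geometric law:
$$\N(N\ge n)=\frac1l\Big(1-\frac Ll\Big)^{n-1},\qquad n\ge1 .$$
The hitting time $\tau_l$ of $l$ satisfies $\N[e^{-k^2\tau_l/2}]=k/\sinh(kl)$. Each further piece requires a descent of size $L$, which contributes a factor $e^{-kL}$. Summing over $k$, we obtain
\begin{equation}\label{geom}
0\le\frac{\bm(a\in\dd a,\ N\ge n)}{\dd a}-\frac1l\Big(1-\frac Ll\Big)^{n-1}\le Ce^{-l-n}.
\end{equation}
In the same way, for $u\ge1$,
\begin{equation}\label{ranges}
\frac{\bm(a\in\dd a,\ b-a>u)}{\dd a}=\frac1u+O(e^{-u}),\qquad
\frac{\bm(a\in\dd a,\ b^\circ-a>u)}{\dd a}=\frac1u+O(u^{-3/2}).
\end{equation}
Only the lower bound in the second estimate needs a comment. By scale invariance the ratio does not depend on $a$. A loop with $a\in[0,1]$ and $b>u+1+\sqrt u$ has a piece for the annulus $(z,u+1+\sqrt u,\sqrt u)$. If this piece makes a circuit, then $b^\circ-a>u$. The bound follows from the first estimate, the Markov property and (\ref{circuit}).

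\subsection{Estimates.}

\paragraph{Crossing probabilities.}
We start with a renewal computation for random coverings, in the spirit of \cite{FFS}.

\begin{lem}\label{cover}
Consider a Poisson process of open intervals whose left endpoints lie in $(0,\infty)$. Assume that intervals longer than $u$ arrive at rate $F(u)$, where $F$ is bounded and $F(u)=\theta/u+O(u^{-3/2})$ as $u\to\infty$. Let $f(s,T)$ be the probability that $[s,T]$ is covered. Then $f(s,T)\le C(s/T)^{1-\theta}$ for $1\le s\le T$, and
$$\lim_{s\to\infty}\ \lim_{T\to\infty}\ (T/s)^{1-\theta}f(s,T)=\beta/\Gamma(\theta).$$
\end{lem}

\proof The probability that $v$ is not covered is $U(v)=\exp(-\int_0^vF)$, and $U(v)\sim c_0v^{-\theta}$ for some $c_0>0$. Components of the covered set start at $v$ at rate $F(0)U(v)$, and their lengths have a common law. Let $H(u)$ be $F(0)$ times the probability that such a length exceeds $u$. Then
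\begin{equation}\label{renew}
f(s,T)=\int_0^sU(v)H(T-v)\,\dd v .
\end{equation}
Taking $s=T$ gives $1-U=U*H$. The Laplace transforms therefore satisfy
$$\hat H(\lambda)=\frac1{\lambda\hat U(\lambda)}-1\ \underset{\lambda\to0}{\sim}\ \frac{\lambda^{-\theta}}{c_0\Gamma(1-\theta)} .$$
Since $H$ is monotone, the Tauberian theorem \cite[XIII.5]{Fel} gives $H(u)\sim u^{\theta-1}/(c_0\Gamma(\theta)\Gamma(1-\theta))$. Both assertions now follow from (\ref{renew}) and $\int_0^sU\sim c_0s^{1-\theta}/(1-\theta)$. \cqfd

Let $1\le s\le T$, and let depths be seen from $0$. We denote by $p(s,T)$ the probability that some cluster of $\cL_{D_0(0)}$ meets $D_T(0)$ and is not contained in $D_s(0)$. We denote by $p^\circ(s,T)$ the probability that $[s,T]$ is covered by those intervals $(a(\gamma),b^\circ(\gamma))$, $\gamma\in\cL_{D_0(0)}$, that are longer than $1$. Both functions increase with $s$, and we set them equal to $1$ for $s>T$.

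\begin{prop}\label{cross}
One has $p(s,T)\le C(s/T)^{1-\theta}$ for all $s,T\ge1$. Moreover, as $s\to\infty$,
$$\limsup_{T\to\infty}\,(T/s)^{1-\theta}p(s,T)\le\frac{\beta}{\Gamma(\theta)}+o(1),\qquad
\liminf_{T\to\infty}\,(T/s)^{1-\theta}p^\circ(s,T)\ge\frac{\beta}{\Gamma(\theta)}-o(1).$$
\end{prop}

\proof The assertion on $p^\circ$ follows from (\ref{ranges}) and Lemma \ref{cover}.

Call a loop \emph{long} if $b-a>1$, and \emph{short} otherwise. The intervals $(a,b)$ of the long loops also satisfy the assumptions of Lemma \ref{cover}; let $f$ refer to them. Reveal the loops in increasing order of $a$. Let $v_1$ be the first uncovered point of $[s,\infty)$, and let $v_{k+1}$ be the first uncovered point of $[v_k+\ell_0,\infty)$. We say that $k$ is a \emph{success} if
\begin{itemize}
\item no long loop has $a\in[v_k,v_k+\ell_0]$, and
\item no chain of short loops with $a\in[v_k,v_k+\ell_0]$ joins the circles of depths $v_k+1$ and $v_k+\ell_0$.
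\end{itemize}
In that case no cluster crosses the closed annulus between these two circles. Indeed, no long loop meets this annulus, and a short loop that meets it has $a\in[v_k,v_k+\ell_0]$.

The $v_k$ are stopping times. The pairs formed by the outcome of trial $k$ and the increment $v_{k+1}-v_k$ are therefore i.i.d. By (\ref{barrier}) and scaling, a success has probability at least some $q'>0$. By Lemma \ref{cover}, $\P(v_{k+1}-v_k>u)\le Cu^{\theta-1}$. Let $\xi$ be the first success. If $\xi=n+1$ and $v_\xi-v_1>u$, then one of the first $n$ increments exceeds $u/n$. Thus
$$\P(v_\xi-v_1>u)\le\sum_{n\ge1}n(1-q')^{n-1}C(u/n)^{\theta-1}\le C'u^{\theta-1}.$$
A crossing from depth $s$ to depth $T$ forces $v_\xi+\ell_0>T$. Hence, for $\eta\in(0,\frac12]$ and $T\ge2s$,
$$p(s,T)\le f\big(s,(1-\eta)T\big)+C(\eta T)^{\theta-1}.$$
The choice $\eta=\frac12$ gives the first assertion. For the second, let $T\to\infty$, then $s\to\infty$, and finally $\eta\to0$. \cqfd

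\paragraph{The number of pieces.}
For the rest of this section we fix $\eps\in(0,\frac1{10}]$, $s_0\ge1$ and a large $L$. The constants $c,C$ may depend on these and on $\theta$. We consider an annulus $(z,t,L)$ with $t$ large, and the soup $\cL_V$, where $V$ is any open set of diameter at most $1$ containing the outer disc. Let $O$ be the event that some cluster meets the closed outer disc and is not contained in $D_{s_0}(z)$. By stopping a chain at its first loop that meets the closed outer disc, we see that $O\in\cG$.

\begin{lem}\label{pieces}
For every $k\ge1$, one has $\E[(1+N)^k]\le C_kt^k$. For every $n\ge0$,
$$\E\big[(1+N)^{1-\theta};\ O,\ N\ge n\big]\le Ce^{-(1-\eps)nL/t}.$$
\end{lem}

\proof By monotonicity we may use the soup in $D_0(z)$. Put $\lambda=(1-\eps/2)L/t$. For $0<a<t-L$ and $l=t-a$, we have $L/l-\lambda\ge\eps L/(2l)$. So (\ref{geom}) gives
\begin{equation}\label{expo}
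\frac{\bm\big[e^{\lambda N}-1;\ a\in\dd a\big]}{\dd a}\le(e^\lambda-1)\sum_{n\ge1}e^{\lambda(n-1)}\Big(\frac1le^{-(n-1)L/l}+Ce^{-l-n}\Big)\le\frac Ct .
\end{equation}
Integrating over $a$ and using Campbell's formula, we get $\E[e^{\lambda N}]\le C$. This proves the first assertion.

Let $\cL'$ be the set of loops that meet the closed outer disc; it determines $N$. Let $a_*$ be the minimum of $t/2$ and of the values $a(\gamma)$, $\gamma\in\cL'$. On $O\cap\{a_*>s_0+1\}$, the remaining loops contain a chain that leaves $D_{s_0}(z)$ and reaches depth $a_*$. These loops are independent of $\cL'$, so Proposition \ref{cross} gives $\P(O\mid\cL')\le C(1+a_*)^{\theta-1}$. By the Mecke formula, (\ref{ranges}) and (\ref{expo}),
\begin{align*}
\E[e^{\lambda N};O]&\le C\,\E[e^{\lambda N}]\Big(t^{\theta-1}+\bm\big[(1+a)^{\theta-1}e^{\lambda N};\ 0<a\le t/2,\ b\ge t-L\big]\Big)\\
&\le C\Big(t^{\theta-1}+\frac1t\int_0^{t/2}(1+a)^{\theta-1}\dd a\Big)\le Ct^{\theta-1}.
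\end{align*}
It remains to note that $(1+N)^{1-\theta}\un_{\{N\ge n\}}\le Ct^{1-\theta}e^{\lambda N}e^{-(1-\eps)nL/t}$. \cqfd

\paragraph{The mass inside an annulus.}
For $x\in D_{t+1}(z)$ and $T\ge2t$, we define two events.
\begin{itemize}
\item $E_T(x)$: some cluster meets $D_T(x)$ and is not contained in $D_t(z)$.
\item $E'_T(x)$: the disc $D_T(x)$ meets a piece, or is joined to a piece by a chain of loops contained in $D_{t+L+1}(x)$.
\end{itemize}
Clearly $E'_T(x)\subset E_T(x)$. The event $E_T(x)$ occurs if and only if $D_T(x)$ meets a piece, or is joined to a piece or to the complement of $D_t(z)$ by a chain of loops contained in the outer disc. Both events therefore depend only on the pieces and on the soup in the outer disc.

\begin{lem}\label{first}
\begin{itemize}
\item[(i)] One has $\P(E_T(x)\mid\cG)\le C\big((1+N)/T\big)^{1-\theta}$.
\item[(ii)] If $L\ge L_0(\eps)$, $n\ge n_0(\eps,L)$ and $T\ge T_0(\eps,L,n,t)$, then for all $x\in D_{t+1}(z)$,
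\begin{align*}
T^{1-\theta}\,\P(E_T(x)\mid\cG)&\le(1+\eps)\beta\,(nL)^{1-\theta}\qquad\text{on }\{N\le n\},\\
T^{1-\theta}\,\P(E'_T(x)\mid\cG)&\ge(1-\eps)\beta\,(nL)^{1-\theta}\qquad\text{on }\{N\ge n\}.
\end{align*}
\end{itemize}
\end{lem}

\proof Depths are now seen from $x$. The starting point of a piece has depth in $[t-1,t+1]$, and
$$D_{t-L+1}(x)\subset D_{t-L}(z)\subset D_{t-L-1}(x).$$
Let $M_n$ be the maximum of $n\ge1$ independent variables with tail $1/v$, $v\ge1$. Then
\begin{equation}\label{pareto}
\E[M_n^{1-\theta}]=\frac{\Gamma(\theta)\Gamma(n+1)}{\Gamma(n+\theta)}\sim\Gamma(\theta)\,n^{1-\theta}.
\end{equation}

\emph{Upper bounds.} Put $t'=t-L-1$, and let $t'+S$ be the maximum of $t+1$ and of the depths reached by the pieces. Given $\cG$ and the pieces, $E_T(x)$ has probability at most $p(S,T-t')$. The depth of a Brownian motion is a local martingale. Hence, for $v\ge L+2$ and $L$ large, a piece reaches depth $t'+v$ with conditional probability at most
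$$(1+O(e^{-L}))\frac{L+2}v\le\frac{L+3}v .$$
So on $\{N\le n\}$, the variable $S$ is stochastically smaller than $(L+3)M_n$, and
$$\P(E_T(x)\mid\cG)\le\E\big[p\big((L+3)M_n,T-t'\big)\big].$$
The first bound of Proposition \ref{cross} and (\ref{pareto}) give (i). That bound also provides the domination needed to let $T\to\infty$ under the expectation. Thus the upper limit of $T^{1-\theta}$ times the right-hand side is at most $(\beta+o(1))(n(L+3))^{1-\theta}$ as $n\to\infty$. This gives the first part of (ii).

\emph{Lower bound.} Put $t''=t+L+1$, and let $t''+S^\circ$ be the largest value of $b^\circ$ among the pieces. By Lemma \ref{topo}, given $\cG$ and the pieces, $E'_T(x)$ has probability at least $p^\circ(S^\circ,T-t'')$ when $S^\circ\ge1$. A piece has $b^\circ>t''+v$ if it reaches depth $t''+v+\sqrt v$ before leaving $D_{t-L+1}(x)$, and then makes a circuit before returning to depth $t''+v$. By (\ref{circuit}), the conditional probability of this is at least
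$$(1-O(e^{-L}))\,\big(1-O(e^{-c\sqrt v})\big)\,\frac{L-2}{2L+v+\sqrt v}\ \ge\ \frac{L-3}v ,$$
provided that $L$ is large and $v\ge v_0(L)\ge L$. So on $\{N\ge n\}$,
$$\P(E'_T(x)\mid\cG)\ge\E\big[p^\circ\big((L-3)M_n,T-t''\big);\ (L-3)M_n>v_0\big].$$
We conclude by Fatou's lemma, Proposition \ref{cross} and (\ref{pareto}). \cqfd

\begin{lem}\label{second}
Let $Y_T=T^{1-\theta}\,|\{x\in D_{t+1}(z):E_T(x)\text{ occurs}\}|$. For every $\eta\in(0,1)$ and every event $E$ determined by $N$,
$$\limsup_{T\to\infty}\E[Y_T^2;E]\le C_\eta\,e^{-4t}\,t^{2-2\theta}\,\P(E)^{1-\eta}.$$
\end{lem}

\proof Let $x\ne y$ be in $D_{t+1}(z)$, and put $u=L+\log(4/|x-y|)$. The annuli $(x,u,L)$ and $(y,u,L)$ have disjoint outer discs, whose closures lie in $D_t(z)$. Let $N_x,N_y$ be their numbers of pieces, and let $\cG'$ be the sigma-field of this pair of annuli. Erasing paths inside $D_t(z)$ does not change $N$, so $E\in\cG'$.

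The events $E_T(x)$ and $E_T(y)$ imply the corresponding events for the two small annuli, and the latter are independent given $\cG'$. If $u\le T/2$, then Lemma \ref{first}(i), H\"older's inequality and Lemma \ref{pieces} give
\begin{align*}
T^{2-2\theta}\,\P\big(E\cap E_T(x)\cap E_T(y)\big)&\le C\,\E\big[(1+N_x)^{1-\theta}(1+N_y)^{1-\theta};E\big]\\
&\le C_\eta\,u^{2-2\theta}\,\P(E)^{1-\eta}.
\end{align*}
The integral of $u^{2-2\theta}$ over $D_{t+1}(z)^2$ is at most $Ce^{-4t}t^{2-2\theta}$. The pairs with $u>T/2$ contribute $O(T^2e^{-T})$. \cqfd

\section{Proof of Theorem \ref{main}.}\label{secproof}

Both sides of (\ref{mainid}) scale like an area, so we may assume that $\diam\Omega\le1$. Fix $k\ge1$ and $\delta\in(0,\frac12)$, and put $s_0=\log(2/\delta)$. Let $\cC$ be the closure of the cluster of the $k$-th largest loop if this set has diameter larger than $\delta$ and lies at distance more than $\delta$ from $\partial\Omega$. Otherwise let $\cC=\emptyset$. It is enough to prove (\ref{mainid}) for this set and every $\delta$. We write $\mu_T$ for $\mu_T^{\cC}$.

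Proposition \ref{cross} shows that, for large $T$,
$$\E[\mu_T(\dd x)]\le T^{1-\theta}p(s_0,T)\un_\Omega(x)\,\dd x\le C\un_\Omega(x)\,\dd x .$$
Hence the laws of $(\cC,\mu_T)$ are tight for the product of the Hausdorff and weak topologies. Let $(\cC,\mu)$ be a limit in law along some sequence $T\to\infty$. Then $\mu$ is a finite measure carried by $\cC$, and almost surely it gives no mass to a given line. We identify $\mu$ by means of the following two theorems.

\begin{thm}\label{upper}
Almost surely, $\mu(A)\le\kappa\,\cH_g(A\cap\cC)$ for every Borel set $A$.
\end{thm}

\noindent For $\alpha>0$, set
$$\Delta^\alpha=\Big\{x\in\cC:\ \limsup_{r\to0}\frac{\mu(\overline B(x,r))}{g(2r)}\le\alpha\Big\}.$$

\begin{thm}\label{small}
For every $\alpha<\kappa$, almost surely $\cH_g(\Delta^\alpha)=0$.
\end{thm}

In both proofs we fix $\eps\in(0,\frac1{10}]$. We then take $L$ so large that Lemma \ref{first}(ii) applies, that $e^{2-2L}\le\eps$, and that the bound in (\ref{circuit}) is at most $\frac12$.

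\subsection{Proof of Theorem \ref{upper}.}

\subsubsection{Large squares.}

We use the grid of levels $t_j=(1+\eps)^j$, and we put $m_j=(1+6\eps)\beta\,(t_j\log j)^{1-\theta}$. A square of level $j$ is cut into exponentially many smaller squares. Those with few pieces obey a law of large numbers, and those with many pieces carry little mass.

\begin{lem}\label{large}
For all large $j$ and every square $Q$ of side $e^{-t_j}$,
$$\limsup_{T\to\infty}\E\big[(\mu_T(Q)-m_j|Q|)^+\big]\le C|Q|\,j^{-1-\eps/2}.$$
\end{lem}

\proof We may assume that $Q$ contains a point of $\Omega$ at distance at least $\delta/2$ from $\partial\Omega$, since otherwise $\mu_T(Q)=0$ for large $T$. Cut $Q$ into $M^2$ equal squares $Q_i$ with centres $z_i$, where $M=\lceil e^{\eps t_j}\rceil$. Write their side as $e^{-t-1}$. Then $t\le(1+\eps)t_j$ and $Q_i\subset D_{t+1}(z_i)$.

Let $N_i$ and $O_i$ refer to the annulus $(z_i,t,L)$ and the soup $\cL_\Omega$. Let $Y_i$ be $T^{1-\theta}$ times the area of the set of $x\in Q_i$ for which $E_T(x)$ occurs for this annulus. With $n=\lceil(1+2\eps)\,t\log j/L\rceil$, we have
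\begin{equation}\label{split}
\mu_T(Q)\le\sum_iY_i\un_{\{N_i\le n\}}+\sum_iY_i\un_{O_i\cap\{N_i>n\}} .
\end{equation}
By Lemmas \ref{first}(i) and \ref{pieces}, the expectation of the second sum is at most
$$C|Q|\,j^{-(1-\eps)(1+2\eps)}\le C|Q|\,j^{-1-\eps/2}.$$

For the first sum, split the indices into a number of classes that depends only on $L$, in such a way that the outer discs within each class are disjoint. Given the sigma-field $\cG$ of a class, the $N_i$ of this class are known and its $Y_i$ are independent. By Lemma \ref{first}(ii), for large $j$ and then large $T$,
$$\E[Y_i\mid\cG]\un_{\{N_i\le n\}}\le(1+\eps)\beta(nL)^{1-\theta}|Q_i|\le m_j|Q_i| .$$
Let $R$ be the sum over the class of the centred variables $(Y_i-\E[Y_i\mid\cG])\un_{\{N_i\le n\}}$. By Lemma \ref{second}, for large $T$,
$$\E[R^2]\le\sum_i\E[Y_i^2]\le CM^2e^{-4t}t^2\le C\,(|Q|\,t/M)^2 .$$
So the positive part of the difference between the first sum in (\ref{split}) and $m_j|Q|$ has expectation at most $C|Q|\,t_je^{-\eps t_j}$. This is smaller than the required bound. \cqfd

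\subsubsection{Proof of Theorem \ref{upper}.}

For each $j$, tile the plane by squares of side $e^{-t_j}$. Almost surely $\mu$ gives no mass to their sides. The mass of an open square is a lower semicontinuous function of the measure, so Lemma \ref{large} gives
$$\E\big[(\mu(Q)-m_j|Q|)^+\big]\le C|Q|\,j^{-1-\eps/2}.$$
Call $Q$ \emph{large} if $\mu(Q)>(1+\eps)m_j|Q|$. In that case $\mu(Q)\le(1+1/\eps)(\mu(Q)-m_j|Q|)$. Only the squares that meet $\Omega$ carry mass, so the expected total mass of the large squares of level $j$ is at most $Cj^{-1-\eps/2}$.

This is summable in $j$. Hence, almost surely, $\mu$-a.e.\ point lies in finitely many large squares. Lemma \ref{comp1} yields
$$\mu(A)\le(1+\eps)^3(1+6\eps)\,\kappa\,\cH_g(A\cap\cC)$$
for all Borel sets $A$, and we let $\eps\to0$ along a sequence. \cqfd

\subsection{Proof of Theorem \ref{small}.}

\subsubsection{Small balls.}

Put $K=8/\eps$, $u_j=K^{2j}$ and $r_j=e^{-u_j-1}$. Fix $z$, from which depths are seen, and let $\cL^j$ be the set of loops of $\cL$ with $u_j/K<a(\gamma)\le Ku_j$. These sets are independent for distinct $j$. Let $G_j(z,T)$ be the event that $\cL^j$ has a cluster $\cC'$ such that
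\begin{itemize}
\item[(a)] some loop of $\cC'$ contains a closed curve that surrounds $D_{u_j}(z)$;
\item[(b)] $\mu_T^{\cC'}(B(z,r_j))\ge(1-5\eps)\,\kappa\,g(2r_j)$.
\end{itemize}
This event is increasing in the set of loops.

\begin{lem}\label{good}
For all large $j$, one has $\liminf_{T\to\infty}\P(G_j(z,T))\ge c\,j^{-1+\eps/4}$.
\end{lem}

\proof Write $t=u_j$ and $r=r_j$. Consider the annulus $(z,t,L)$ for the soup in $V=D_{t/K}(z)$. Let $n=\lceil(1-\eps)\,t\log j/L\rceil$ and $E=\{N\ge n\}$. By (\ref{geom}), for large $j$,
$$\bm\big(t/K<a<2t/K,\ N\ge n\big)\ge\frac1K\Big(1-\frac{L}{(1-2/K)t}\Big)^{n-1}\ge\frac1K\,j^{-1+\eps/2},$$
because $(1-\eps)/(1-\eps/4)<1-\eps/2$. A single such loop forces $E$, so $\P(E)\ge c\,j^{-1+\eps/2}$.

Let $Y'$ be $T^{1-\theta}$ times the area of the set of $x\in D_{t+1}(z)\setminus D_{t+L}(z)$ for which $E'_T(x)$ occurs. Then $Y'\le Y_T$. By Lemma \ref{first}(ii), for large $T$,
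$$\E[Y';E]\ge m\,\P(E),\qquad\text{where}\quad m=(1-\eps)^2\beta\,\pi r^2(nL)^{1-\theta}.$$
Let $E'=E\cap\{Y'>(1-\eps)m\}$. By the Cauchy--Schwarz inequality,
$$\eps\,m\,\P(E)\le\E[Y';E']\le\E[Y_T^2;E]^{1/2}\,\P(E')^{1/2}.$$
Since $m\ge ce^{-2t}t^{1-\theta}$, Lemma \ref{second} with $\eta=\eps/4$ gives
$$\liminf_{T\to\infty}\P(E')\ge c\,\P(E)^{1+\eps/4}\ge c\,j^{-1+\eps/4}.$$
By (\ref{circuit}), the probability that $E$ occurs and no piece makes a circuit is at most $2^{-n}$. This is negligible in comparison.

Suppose now that $E'$ occurs and that some piece makes a circuit. Every loop that has a piece crosses the annulus, so it meets this circuit. These loops belong to $\cL^j$. So do the loops used in the events $E'_T(x)$ that define $Y'$, because they lie in $D_t(z)\setminus D_{t+L+1}(z)$. Therefore a single cluster $\cC'$ of $\cL^j$ satisfies (a) and $\mu_T^{\cC'}(B(z,r))\ge Y'$. Finally, $\log j\sim\log\log u_j$, so for large $j$,
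$$(1-\eps)m\ge(1-\eps)^4\beta\pi r^2(t\log j)^{1-\theta}\ge(1-5\eps)\,\kappa\,g(2r).$$
Thus (b) holds as well. \cqfd

For a large integer $J$, put $t_*=u_{2J+1}$. Given a measure $\nu$, we say that the ball $D_{t_*}(z)$ is \emph{$J$-small for $\nu$} if it meets $\cC$ and
$$\nu(\overline B(z,r_j))<(1-5\eps)\,\kappa\,g(2r_j)\qquad\text{for all }J\le j\le2J .$$

\begin{lem}\label{count}
For all large $J$ and all $z$,
$$\P\big(D_{t_*}(z)\text{ is $J$-small for }\mu\big)\le C\,t_*^{\theta-1}\exp(-cJ^{\eps/4}).$$
\end{lem}

\proof We may assume that $z\in\Omega$ and $\dist(z,\partial\Omega)\ge\delta/2$. Then $\cL^j\subset\cL_\Omega$ for $j\ge J$. Let $O_*$ be the event that some cluster of $\cL_\Omega$ meets $D_{t_*}(z)$ and is not contained in $D_{s_0}(z)$. It is increasing, and $\P(O_*)\le Ct_*^{\theta-1}$ by Proposition \ref{cross}.

Suppose that $\cC$ meets $D_{t_*}(z)$, so that $O_*$ occurs. Suppose also that $G_j(z,T)$ occurs for some $j\in[J,2J]$. Since $\diam\cC>\delta$, a chain of loops of $\cC$ crosses the closed curve in (a). Hence $\cC'\subset\cC$, and by (b) the ball is not $J$-small for $\mu_T$. The Harris--FKG inequality and the independence of the $\cL^j$ therefore give
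$$\P\big(D_{t_*}(z)\text{ is $J$-small for }\mu_T\big)\le\P(O_*)\prod_{j=J}^{2J}\big(1-\P(G_j(z,T))\big).$$
By Lemma \ref{good}, the upper limit of the right-hand side as $T\to\infty$ is at most the stated bound. Being $J$-small is an open condition on the pair $(\cC,\nu)$, so the bound passes to the limit $(\cC,\mu)$. \cqfd

\subsubsection{Proof of Theorem \ref{small}.}

Choose $\eps$ such that $(1-5\eps)\kappa>\alpha$. Let $S_J$ be the number of points $z$ of the lattice $e^{-t_*}\mathbb Z^2$ for which $D_{t_*}(z)$ is $J$-small for $\mu$. Only $O(e^{2t_*})$ lattice points can contribute, and $g(2e^{-t_*})\le Ce^{-2t_*}t_*^{1-\theta}\log J$. By Lemma \ref{count},
$$\E\big[S_J\,g(2e^{-t_*})\big]\le C\log J\,\exp(-cJ^{\eps/4}).$$
Hence $\sum_JS_J\,g(2e^{-t_*})<\infty$ almost surely, where $t_*=t_*(J)$.

Let $x\in\Delta^\alpha$ and let $z$ be a nearest lattice point. Then $x\in D_{t_*}(z)$ and $\overline B(z,r_j)\subset\overline B(x,r_j+e^{-t_*})$. Moreover $e^{-t_*}/r_j\to0$ as $J\to\infty$, uniformly in $j\le2J$. So $D_{t_*}(z)$ is $J$-small for all large $J$. Consequently, for every $J_0$, the counted balls with $J\ge J_0$ cover $\Delta^\alpha$. Letting $J_0\to\infty$ gives $\cH_g(\Delta^\alpha)=0$. \cqfd

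\subsection{Proof of Theorem \ref{main}.}

Let $\alpha<\kappa$. By Lemma \ref{comp2} and Theorem \ref{small}, almost surely, for all Borel sets $A$,
$$\mu(A)\ge\alpha\,\cH_g\big((A\cap\cC)\setminus\Delta^\alpha\big)=\alpha\,\cH_g(A\cap\cC).$$
Let $\alpha$ increase to $\kappa$ along a sequence and use Theorem \ref{upper}. We obtain $\mu=\kappa\cH_g(\,\cdot\cap\cC)$ almost surely. In particular $\cH_g(\cC)<\infty$.

Every subsequential limit of $(\cC,\mu_T)$ is thus the pair $(\cC,\Psi(\cC))$, where $\Psi(\cC)=\kappa\cH_g(\,\cdot\cap\cC)$. The first coordinate does not depend on $T$, and by Lusin's theorem $\Psi$ is continuous on a compact set of probability arbitrarily close to one. It follows that $\mu_T\to\Psi(\cC)$ in probability. This proves (\ref{mainid}).

It remains to prove positivity. Let $F_t(z)$ be the event that $\cL_{D_t(z)}$ has a cluster that contains a loop disconnecting $z$ from infinity, and whose closure has positive $\cH_g$-measure. By scaling, $\P(F_t(z))$ does not depend on $(t,z)$.

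This probability is positive. To see this, fix a large $j$ and consider the soup in $D_{u_j/K}(z)$. Only finitely many of its clusters satisfy (a), because only finitely many loops do. By Lemma \ref{good}, with a probability bounded below as $T\to\infty$, the sum of their masses $\mu_T^{\cC'}(\mathbb C)$ is at least $(1-5\eps)\kappa g(2r_j)$. Applying (\ref{mainid}) in this disc shows that, with positive probability, one of them has a closure of positive $\cH_g$-measure.

The events $F_t(z)$ decrease with $t$. Their intersection therefore has positive probability, and it depends only on the loops contained in an arbitrarily small disc around $z$. By Kolmogorov's zero-one law it has probability one.

Now let $\gamma\subset\Omega$ be a fixed non-constant loop, let $U$ be an open set that meets $\gamma$, and pick $z\in\gamma\cap U$. For large $t$, the closed disc $\overline{D_t(z)}$ lies in $U\cap\Omega$ and does not contain $\gamma$. The cluster provided by $F_t(z)$ then meets $\gamma$. So the closed cluster of $\gamma$ in $\cL_\Omega\cup\{\gamma\}$ almost surely has positive $\cH_g$-measure in $U$. By the Mecke formula, this holds almost surely for all loops $\gamma\in\cL_\Omega$ and all rational discs $U$ that meet $\gamma$. An open set that meets the closure of a cluster meets one of its loops, so the proof is complete. \cqfd

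\end{document}
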